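\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wind}{wind}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Topological Overlap from Spectral Expansion in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $d$-dimensional complex whose links are sufficiently good spectral expanders has the topological overlapping property, and is a coboundary expander, in the Hamming norm, over every field of characteristic zero. Unlike the criterion of Evra and Kaufman and its successors, ours assumes no coboundary expansion of the links, and it applies to the complex itself rather than to a skeleton. In particular, Ramanujan complexes of large thickness are themselves topological expanders. For partite complexes a second eigenvalue of $e^{-O(d\log d)}$ suffices, and we show that an exponentially small one is necessary.
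\end{abstract}

\section{Introduction}

A graph with a spectral gap has no sparse cut, and so every continuous map from it to the line has a large fiber. In higher dimensions these properties have led to two separate theories. The spectral one goes back to Garland \cite{Gar}, and works with real cochains and Euclidean norms. The combinatorial and topological one, initiated by Linial--Meshulam \cite{LM} and Gromov \cite{Gro}, works with $\F_2$-cochains and Hamming norms. (See \cite{Lub} for a survey of both.) This paper shows how to pass from spectral to topological expansion, and nearly determines how large a spectral gap is needed.

\subsection{Spectral and topological expansion}

By a \emph{$d$-complex} we mean a finite pure simplicial complex $X$ of dimension $d\ge1$, with a positive probability measure on its set $X(d)$ of $d$-faces. The reader may take this measure to be uniform. It induces a probability measure $\|\cdot\|$ on each $X(k)$, and weights on all links. We call $X$ \emph{partite} if its vertices have $d+1$ colors and each $d$-face has one vertex of each color.

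\begin{dfn}
A $d$-complex $X$ has the \emph{$c$-topological overlapping property} if each continuous $f\colon X\to\R^d$ admits a point $p$ with
\[
\|\{\tau\in X(d): p\in f(\tau)\}\|\ge c.
\]
It is a \emph{$\lambda$-local spectral expander}, where $0<\lambda\le1$, if for each face $\sigma$ with $0\le|\sigma|\le d-1$ the random walk on the graph of the link $X_\sigma$ has second largest eigenvalue at most $\lambda$.
\end{dfn}

Gromov asked for bounded degree complexes with the overlapping property. They were found by Kaufman, Kazhdan and Lubotzky \cite{KKL} for $d=2$, and by Evra and Kaufman \cite{EK} for all $d$. The main theorem of \cite{EK} assumes that $X$ has bounded degree, that its proper links are $\F_2$-coboundary expanders, and that the graphs of all its links satisfy a mixing inequality, which is verified through eigenvalues. It concludes that the $(d-1)$-skeleton of $X$ is a cosystolic expander, and hence, by \cite{Gro,DKW}, that this skeleton has the overlapping property.

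Kaufman and Mass \cite{KM} improved the constants, and Dikstein and Dinur \cite{DD} removed the dependence on the degree. Bounded degree $\F_2$-coboundary expanders have since been constructed, in dimension two in \cite{CL} and in all higher dimensions in \cite{OAI}, again as skeletons. This line of work relies on coboundary expansion of the links, and it loses at least one dimension.

Spectral expansion alone is known to give overlap for maps that are affine on each face \cite{FGLNP,Opp2}. In a related direction, Bader and Sauer \cite{BS} deduced from property (T) a Riemannian waist inequality in codimension two, by way of expansion in the $\ell^1$-norm. This leaves a basic question.

\begin{que}\label{que}
Does local spectral expansion imply the topological overlapping property? If so, how small must $\lambda$ be?
\end{que}

\subsection{A spectral criterion}

For a field $\F$ and a cochain $f\in C^k(X;\F)$, let $\|f\|$ be the measure of the support of $f$. We use the augmented cochain complex, so $B^0$ consists of the constants. We say that $X$ is an \emph{$\epsilon$-coboundary expander over $\F$} if
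\[
\|\delta f\|\ge\epsilon\cdot\min_{b\in B^k(X;\F)}\|f-b\|\qquad\text{for all }0\le k\le d-1\text{ and }f\in C^k(X;\F).
\]

\begin{thm}[Main Theorem]\label{thm-main}
Let $X$ be a $d$-complex, and put
\[
\theta=(2d+2)^{-(6d+9)}\ \text{ if $X$ is partite},\qquad \theta=\bigl(2^{d+3}(d+1)^2\bigr)^{-(2d+3)}\ \text{ in general}.
\]
If $X$ is a $\theta$-local spectral expander, then:
\begin{enumerate}
\item $X$ is a $\theta$-coboundary expander over every field of characteristic zero.
\item $X$ has the $\theta$-topological overlapping property.
\end{enumerate}
\end{thm}

The first statement is false over $\F_2$, see \cite{GW,KKL}. The second remains true when $\R^d$ is replaced by any finite $d$-dimensional complex $Z$ with $H_d(Z;\Q)=0$ (Theorem \ref{thm-target}).

\subsection{The size of the spectral gap}

Garland's theorem gives the vanishing of real cohomology below the top dimension as soon as $\lambda<1/d$. One would hope that the same condition, or at least a polynomial one, implies overlap. Our second result shows that it does not.

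\begin{thm}\label{thm-counter}
For every $d\ge500$ and every $c>0$ there is a partite $d$-complex, with the uniform measure, which is a $(10\cdot2^{-d/150})$-local spectral expander and does not have the $c$-topological overlapping property.
\end{thm}

Let $\lambda^*(d)$ be the supremum of those $\lambda$ for which all partite $\lambda$-local spectral expanders of dimension $d$ have a common positive overlap constant. The two theorems give
\begin{equation}\label{eq-threshold}
e^{-O(d\log d)}\le\lambda^*(d)\le e^{-\Omega(d)},
\end{equation}
which answers Question \ref{que} for partite complexes up to a factor $\log d$ in the exponent.

\subsection{Ramanujan complexes}

The overlapping property was proved in \cite{EK} for the codimension one skeletons of Ramanujan complexes. We obtain it for the complexes themselves.

\begin{cor}\label{cor-ram}
Let $\mathcal B$ be a locally finite irreducible affine building of dimension $d\ge2$, in which every $(d-1)$-face lies in at least $q+1$ chambers. Let $X$ be a finite simplicial complex covered by $\mathcal B$, for instance a Ramanujan complex, and let $\theta$ be as in Theorem \ref{thm-main}. If $q\ge12\theta^{-2}$, then $X$ is a $\theta$-coboundary expander over $\Q$ and has the $\theta$-topological overlapping property.
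\end{cor}

\begin{cor}\label{cor-const}
For every $d\ge2$ there is an explicit infinite family of bounded degree $d$-complexes with the $(2d+2)^{-(6d+9)}$-topological overlapping property.
\end{cor}

The best earlier constant that we know of for bounded degree complexes is $e^{-O(d^7\log d)}$ \cite{DD}. Ours is $e^{-O(d\log d)}$, which is the form of Gromov's bound for the complete complex.

\subsection{Organization of the paper}

Section \ref{sec-pre} fixes notation and proves a sampling lemma. Section \ref{sec-main} proves Theorem \ref{thm-main}. Section \ref{sec-counter}, which is independent of it, proves Theorem \ref{thm-counter}. Section \ref{sec-ram} derives the corollaries and lists what remains open.

\section{Preliminaries on complexes and links}\label{sec-pre}

\subsection{Complexes}

Choose a random $d$-face of $X$, and list its vertices $v_0,\dots,v_d$ in a uniformly random order. A \emph{random face of size $j$} is $\{v_0,\dots,v_{j-1}\}$, and for $S\subset X(j-1)$ the number $\|S\|$ is the probability that this face lies in $S$. We reserve $\|\cdot\|$ for this measure, and write $|\cdot|_2$ for $L^2$-norms with respect to probability measures. We put $x_+=\max(x,0)$ and abbreviate $\sigma\cup\{v\}$ to $\sigma\cup v$.

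\subsection{Links}

Let $\sigma$ be a face of size $j\le d$. For a real function $g$ on the vertices of the link $X_\sigma$, put
\[
P_\sigma g=\E\bigl[g(v_j)\,\big|\,\{v_0,\dots,v_{j-1}\}=\sigma\bigr].
\]
We also write $P_\sigma$ for the corresponding measure on $X_\sigma(0)$. If $j\le d-1$, the random walk on the link is the self-adjoint operator $(A_\sigma g)(v)=P_{\sigma\cup v}\,g$ on $L^2(P_\sigma)$. In a $\lambda$-local spectral expander it satisfies
\begin{equation}\label{eq-spec}
\langle g,A_\sigma g\rangle\le(P_\sigma g)^2+\lambda|g|_2^2 .
\end{equation}

\subsection{A sampling lemma}

Until the end of Section \ref{sec-main} we use the constants
\[
\kappa=\begin{cases}d+1&\text{in the partite case,}\\ 2^d&\text{in the general case,}\end{cases}\qquad M=8(d+1)^2\kappa .
\]
In both cases $\theta=M^{-(2d+3)}$. The next lemma says that passing to a deeper link rarely increases the average of a non-negative function by more than the factor $\kappa$.

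\begin{lem}\label{lem-sample}
Let $X$ be a $\lambda$-local spectral expander, let $\mu\in X$ and $|\mu|\le j\le d$, and let $g\ge0$ be a function on $X_\mu(0)$. If $\sigma$ is a random face of size $j$ conditioned to contain $\mu$, then
\[
\bigl(\E_\sigma(P_\sigma g-\kappa P_\mu g)_+^2\bigr)^{1/2}\le M\sqrt\lambda\cdot(P_\mu g^2)^{1/2}.
\]
\end{lem}

\begin{proof}
Assume $P_\mu g^2=1$. Build $\sigma$ from $\mu$ by adding random vertices one at a time, $\mu=\mu_0\subset\dots\subset\mu_s=\sigma$, where $s\le d$.

\emph{The general case.} Fix $\rho\supset\mu$ with $|\rho|\le d-1$, and work in $L^2(P_\rho)$. The expression $[h]=((P_\rho h)^2+\lambda|h|_2^2)^{1/2}$ is a norm. For $f\ge0$, \eqref{eq-spec} gives
\[
2\langle f,A_\rho g\rangle\le\langle f+g,A_\rho(f+g)\rangle\le([f]+[g])^2 .
\]
Rescaling $f$ so that $[f]=[g]$, we get the homogeneous inequality
\[
\langle f,A_\rho g\rangle\le2[f][g]\le2P_\rho f\cdot P_\rho g+6\sqrt\lambda\,|f|_2|g|_2 .
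\]
The choice $f=(A_\rho g-2P_\rho g)_+$ yields $|(A_\rho g-2P_\rho g)_+|_2\le6\sqrt\lambda\,(P_\rho g^2)^{1/2}$. Since $\E P_{\mu_i}g^2=1$, it follows that $P_{\mu_{i+1}}g\le2P_{\mu_i}g+e_i$, with random variables $e_i\ge0$ satisfying $|e_i|_2\le6\sqrt\lambda$. Iterating, $P_\sigma g\le2^dP_\mu g+e$ with $|e|_2\le6\cdot2^d\sqrt\lambda\le M\sqrt\lambda$.

\emph{The partite case.} For a color $b$ missing from a face $\rho$, let $P^b_\rho$ be $P_\rho$ conditioned on the color $b$. Thus $P_\rho$ is the average of the $P_\rho^b$. Suppose that $\rho$ misses $r\ge2$ colors, among them $a\ne b$. Let $f,h$ be supported on these two colors, with mean zero and norm one for $P^a_\rho$ and $P^b_\rho$ respectively. Applying \eqref{eq-spec} to $f+h$ gives
\[
\tfrac{2}{r(r-1)}\,\E[f(u)h(v)]\le\tfrac{2}{r}\lambda ,
\]
where $uv$ is a random edge of $X_\rho$ with colors $a,b$. Hence the function $u\mapsto P^b_{\rho\cup u}g-P^b_\rho g$ has norm at most $d\lambda(P_\rho^bg^2)^{1/2}$ in $L^2(P^a_\rho)$.

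Now condition on the sequence of colors added to $\mu$, and let $b$ be a color missing from $\sigma$. Summing over the $s$ steps,
\[
|P^b_\sigma g-P^b_\mu g|_2\le d^2\lambda(P^b_\mu g^2)^{1/2}\le(d+1)^3\lambda\le M\sqrt\lambda .
\]
Moreover $P_\mu^bg\le(d+1)P_\mu g$. Averaging over $b$, and then over the sequence of colors, proves the lemma.
\end{proof}

\section{Spectral criterion for topological overlap}\label{sec-main}

Both parts of Theorem \ref{thm-main} will follow from one statement: the damage done to $X$ by deleting a few faces can be repaired by deleting a few more.

\begin{dfn}[Dense subcomplex]
Put $\eta=\frac1{2d+2}$. A subcomplex $Y\subset X$ is \emph{dense} if
\[
P_\sigma\{v:\sigma\cup v\notin Y\}\le\eta\qquad\text{for every }\sigma\in Y\text{ with }0\le|\sigma|\le d.
\]
The void complex, which has no faces at all, counts as dense.
\end{dfn}

A union of dense subcomplexes is dense. Every face of a dense subcomplex $Y$ lies in a $d$-face of $Y$.

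\begin{thm}[Pruning]\label{thm-prune}
Let $X$ be a $\theta$-local spectral expander, and let $S\subset X(r)$ for some $0\le r\le d$. Then there is a dense subcomplex $Y$, containing no member of $S$, such that
\[
\|X(k)\setminus Y\|\le\theta^{-1}\|S\|\qquad\text{for all }0\le k\le d .
\]
\end{thm}

\subsection{Sketch of the proof}

For graphs, Theorem \ref{thm-prune} is the familiar pruning of an expander: one keeps deleting vertices that have lost too many edges. In higher dimensions deletions spread both up and down between the dimensions, and we do not follow this process. Instead we find a function $\psi\ge0$ on the faces, large on $S$ and small in $L^2$, whose sum $\Phi(\sigma)$ over the subfaces of $\sigma$ grows very little when a random vertex is added to $\sigma$. The subcomplex $Y$ is cut out by upper bounds on $\Phi$. The function $\psi$ plays the role of the fat faces of \cite{EK}, and the use of $L^2$ averages for this purpose follows \cite{DD}.

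Garland's argument is robust enough to show that dense subcomplexes have no rational cohomology below dimension $d$. So a cochain whose coboundary is supported on $S$ agrees with a coboundary on $Y$. If a map had only small fibers, we could use the subcomplexes that avoid these fibers to build a chain map contradicting the Hopf trace formula.

\subsection{Proof of Theorem \ref{thm-prune}}

Put $N=2(d+1)^2$ and $L=3N\kappa$, so that $1+L\le M$. Put
\[
b_j=(d+2)L^{d+1-j}\sqrt{\|S\|}\qquad(0\le j\le d+1).
\]
For a function $\psi$ on the faces of $X$, including $\emptyset$, let $|\psi|_{2,j}$ be its $L^2$-norm on a random face of size $j$, and write $\psi_\mu(v)=\psi(\mu\cup v)$.

\begin{pro}\label{pro-psi}
There is $\psi\colon X\to[0,\infty)$ such that $\psi\ge d+2$ on $S$, $|\psi|_{2,j}\le b_j$ for all $j$, and
\begin{equation}\label{eq-super}
\sum_{\mu\subset\sigma}P_\sigma\psi_\mu\le\frac1N\sum_{\mu\subset\sigma}\psi(\mu)\qquad\text{whenever }|\sigma|\le d .
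\end{equation}
\end{pro}

\begin{proof}
Let $\mathcal K$ be the compact convex set of all $\psi\ge0$ with $|\psi|_{2,j}\le b_j$ for every $j$. Define $T\psi(\sigma)=(d+2)1_S(\sigma)$ if $|\sigma|=d+1$, and otherwise
\[
T\psi(\sigma)=(d+2)1_S(\sigma)+N\kappa P_\sigma\psi_\sigma+N\sum_{\mu\subsetneq\sigma}(P_\sigma\psi_\mu-\kappa P_\mu\psi_\mu)_+ .
\]
We claim that $T\mathcal K\subset\mathcal K$. The bound for faces of size $d+1$ is clear, so let $j\le d$. The first term has norm at most $b_{d+1}\le b_j/3$. By Jensen's inequality, the second has norm at most $N\kappa b_{j+1}=b_j/3$. For the third, write $\sigma=\{v_0,\dots,v_{j-1}\}$, and apply Lemma \ref{lem-sample} to each set of positions that $\mu$ can occupy. As $M\sqrt\theta\le M^{-d}$, the norm is at most
\[
NM^{-d}\sum_{i<j}\binom ji b_{i+1}=\frac{Nb_j}{L}M^{-d}\sum_{i<j}\binom jiL^{j-i}\le\frac{b_j}3\,M^{-d}(1+L)^d\le\frac{b_j}3 .
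\]
This proves the claim. The map $T$ is continuous, so by Brouwer's theorem it has a fixed point $\psi\in\mathcal K$. Clearly $\psi\ge d+2$ on $S$. Finally,
\[
\sum_{\mu\subset\sigma}P_\sigma\psi_\mu\le\sum_{\mu\subsetneq\sigma}\kappa P_\mu\psi_\mu+\Bigl(\kappa P_\sigma\psi_\sigma+\sum_{\mu\subsetneq\sigma}(P_\sigma\psi_\mu-\kappa P_\mu\psi_\mu)_+\Bigr)\le\sum_{\mu\subsetneq\sigma}\frac{\psi(\mu)}N+\frac{\psi(\sigma)}N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-prune}]
With $\psi$ as above, put $\Phi(\sigma)=\sum_{\mu\subset\sigma}\psi(\mu)$ and
\[
Y=\{\sigma\in X:\ \Phi(\rho)<|\rho|+1\text{ for all }\rho\subset\sigma\}.
\]
This is a subcomplex. It contains no member of $S$, since $\Phi\ge d+2$ on $S$.

Let $\sigma\in Y$ with $|\sigma|\le d$, and let $v\in X_\sigma(0)$ satisfy $\sigma\cup v\notin Y$. Then some $\rho\subset\sigma$ has $\Phi(\rho\cup v)\ge|\rho|+2$, while $\Phi(\rho)<|\rho|+1$. Therefore
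\[
\sum_{\mu\subset\sigma}\psi_\mu(v)\ge\sum_{\mu\subset\rho}\psi_\mu(v)=\Phi(\rho\cup v)-\Phi(\rho)>1 .
\]
By \eqref{eq-super} and Markov's inequality, such $v$ have $P_\sigma$-measure at most $\Phi(\sigma)/N\le(d+1)/N=\eta$. So $Y$ is dense.

Since $\Phi$ increases under inclusion, $\Phi\ge1$ outside $Y$. Hence
\[
\|X(k)\setminus Y\|\le|\Phi|_{2,k+1}^2\le\Bigl(\sum_i\binom{d+1}ib_i\Bigr)^2=(d+2)^2(1+L)^{2d+2}\|S\|\le M^{2d+3}\|S\|.\qedhere
\]
\end{proof}

\subsection{Dense subcomplexes are acyclic}

The following is Garland's computation \cite{Gar}, with an error term.

\begin{lem}\label{lem-acyclic}
Let $X$ be a $\lambda$-local spectral expander with $\lambda<\frac1{2d}$, and let $Y$ be a non-void dense subcomplex. Then the reduced homology and cohomology of $Y$, over any field of characteristic zero, vanish in dimensions $0,\dots,d-1$.
\end{lem}

\begin{proof}
By universal coefficients it suffices to treat real cohomology. Let $k\le d-1$, and let $f$ be a real $k$-cocycle of $Y$, viewed as an alternating function on ordered faces and extended by zero to $X$. Choose $f$ in its cohomology class in $Y$ so that $|f|_2$ is minimal. Then for every ordered face $\mu$ of size $k$, the function $f_\mu(v)=f(\mu,v)$ satisfies $P_\mu f_\mu=0$. Indeed, for $\mu\in Y$ this is orthogonality to the coboundary of $\mu$, and for $\mu\notin Y$ we have $f_\mu=0$.

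Let $t=(v_0,\dots,v_{k+1})$ be a random ordered face of $X$, and put $a_i=(-1)^if(t\setminus v_i)$. Then $\E a_i^2=|f|_2^2$. For $i\ne j$, \eqref{eq-spec} gives $\E a_ia_j=-\E_\mu\langle f_\mu,A_\mu f_\mu\rangle\ge-\lambda|f|_2^2$. Thus
\[
\E\Bigl(\sum_ia_i\Bigr)^2\ge(k+2)\bigl(1-(k+1)\lambda\bigr)|f|_2^2 .
\]
On the other hand $\sum_i a_i=0$ when $t\in Y$, and $a_i\ne0$ only when $t\setminus v_i\in Y$. By Cauchy--Schwarz and density,
\[
\E\Bigl(\sum_ia_i\Bigr)^2\le(k+2)\sum_i\E\bigl[a_i^2\,1_{t\notin Y}\bigr]\le(k+2)^2\eta\,|f|_2^2 .
\]
Since $(k+1)\lambda+(k+2)\eta<1$, we conclude that $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

\begin{proof}[Proof of part 1]
Let $f\in C^k(X;\F)$ with $k\le d-1$, and apply Theorem \ref{thm-prune} to the support $S$ of $\delta f$. The restriction of $f$ to $Y$ is a cocycle. By Lemma \ref{lem-acyclic} it is the coboundary of a cochain $u$ of $Y$, which we extend by zero. (If $Y$ is void, take $u=0$.) Then $f-\delta u$ vanishes on $Y$, so $\|f-\delta u\|\le\theta^{-1}\|\delta f\|$.
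\end{proof}

Part 2 is the case of the next theorem in which $Z$ is a $d$-simplex containing $f(X)$. The proof uses acyclic carriers. When $Z$ is a tree, it amounts to the well-known argument that a haven obstructs small tree-width \cite{ST}.

\begin{thm}\label{thm-target}
Let $X$ be a $d$-complex which is a $\theta$-local spectral expander, and let $Z$ be a finite simplicial complex of dimension at most $d$. If a continuous map $f\colon X\to Z$ is zero on $H_d(X;\Q)$, then for some $p\in Z$ the set $S_p=\{\tau\in X(d):p\in f(\tau)\}$ has $\|S_p\|\ge\theta$.
\end{thm}

\begin{proof}
Suppose that $\|S_p\|<\theta$ for all $p$, and fix a metric on $Z$. The sets $f(\tau)$ are compact and finite in number. So there is $r>0$ such that any of them that come within distance $r$ of a single point have a point in common. Subdivide $Z$ so that its simplices have diameter less than $r/2$. For a nonempty simplex $t$ of $Z$, put
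\[
S(t)=\{\tau\in X(d):\dist(x,f(\tau))\le r\text{ for every vertex }x\text{ of }t\}.
\]
Then $S(t)\subset S_p$ for some $p$, so $\|S(t)\|<\theta$. Let $Y(t)$ be the union of all dense subcomplexes that contain no member of $S(t)$. It is dense, and it is non-void by Theorem \ref{thm-prune}. If $t'\subset t$, then $S(t)\subset S(t')$, and so $Y(t')\subset Y(t)$.

We construct a chain map $g\colon C_*(Z;\Q)\to C_*(X;\Q)$ with $g(t)$ supported in $Y(t)$. Send each vertex $t$ to a vertex of $Y(t)$. If $\dim t\ge1$ and $g$ is defined in lower dimensions, then $g(\partial t)$ is a reduced cycle of $Y(t)$ of dimension at most $d-1$. By Lemma \ref{lem-acyclic} it bounds a chain in $Y(t)$, which we take as $g(t)$.

Let $f'$ be a simplicial approximation of $f$, defined on a subdivision of $X$. Then $\dist(f(y),f'(y))<r/2$ for all $y$. Let $h\colon C_*(Z;\Q)\to C_*(Z;\Q)$ be the composition of $g$, subdivision and $f'$. Every point $y$ of $Y(t)$ lies in a $d$-face outside $S(t)$. So $f(y)$ is at distance more than $r$ from some vertex of $t$, and therefore $f'(y)\notin t$. Thus $t$ does not occur in $h(t)$, and $h$ has trace zero in every dimension. By the Hopf trace formula its Lefschetz number is $0$.

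On homology, however, $h_*=f_*g_*$. This vanishes in dimension $d$ by assumption, and in dimensions $1,\dots,d-1$ by Lemma \ref{lem-acyclic} applied to $Y=X$. It has trace $1$ on $H_0$, because $X$ is connected. So the Lefschetz number is $1$, a contradiction.
\end{proof}

\section{Spectral expanders without overlap}\label{sec-counter}

This section proves Theorem \ref{thm-counter}. Throughout, $d\ge500$, $[d]=\{0,\dots,d\}$, and
\[
m=\lfloor d/6\rfloor,\qquad\alpha=(8/9)^m .
\]
Note that $\alpha\le1/2$ and $8\alpha^{1/4}<10\cdot2^{-d/150}$.

\subsection{Sketch of the construction}

Start with an affine map to $\R^d$. Let $C$ be a cube and $z$ an integral $(d-1)$-cochain, and add $z(\sigma)$ copies of $\partial C$ to the image of each $(d-1)$-face $\sigma$. Inside $C$, the winding number of the boundary of a $d$-face $\tau$ changes by $\delta z(\tau)$. Given enough cochains with nearly prescribed coboundaries, we can make most winding numbers vanish at every point, and then fill in the $d$-faces with little overlap.

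We plant such cochains in a random complex, as Gundert and Wagner \cite{GW} did over $\F_2$. Over $\Z$, Garland's theorem forbids planting a nontrivial cocycle. But around a vertex of color $0$, the equation $\delta z=0$ can be arranged to fail with probability only $\alpha$, at no spectral cost. We pass these failures on to other vertices of color $0$, around which $z$ takes much larger values. This costs $O(\alpha^{1/4})$ in the eigenvalue, however many times it is repeated.

\subsection{Models}

The \emph{maximal correlation} of finitely valued random variables $U,V$ is the maximum of $\E f(U)g(V)$ over $f(U),g(V)$ of mean zero and variance at most one. It is the second singular value of their normalized joint probability matrix. If $(U_s,V_s)$ are finitely many independent pairs, then the maximal correlation of $(U_s)_s$ and $(V_s)_s$ is the largest of those of the pairs \cite{Wit}.

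\begin{dfn}[Model]
A \emph{model} is a family of finitely valued random variables $\omega=(\omega_I)$, called labels, indexed by the sets $\emptyset\ne I\subsetneq[d]$. Write $\omega^J=(\omega_I)_{I\subset J}$. The model has \emph{correlation at most $\lambda$} if for every $J$ and all distinct $i,j\notin J$, conditioned on any value of $\omega^J$, the maximal correlation of $\omega^{J\cup i}$ and $\omega^{J\cup j}$ is at most $\lambda$.
\end{dfn}

By the above, an independent product of models of correlation at most $\lambda$ has correlation at most $\lambda$.

\begin{lem}\label{lem-real}
Let $\omega$ be a model of correlation at most $\lambda$, and let $\lambda<\lambda'\le1$ and $\nu>0$. There is a partite $\lambda'$-local spectral expander $X$ of dimension $d$, with the uniform measure, whose faces of color set $I$ are labeled by values of $\omega_I$, such that:
\begin{itemize}
\item The labels of the subfaces of each $d$-face form a possible value of $\omega$. For a random $d$-face, their law is within $\nu$ of that of $\omega$ in total variation.
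\item Each $(d-1)$-face lies in at most a $\nu$-fraction of the $d$-faces.
\end{itemize}
\end{lem}

\begin{proof}
Take the complete partite complex with $n$ vertices of each color. Label each face of color set $I$ independently and uniformly from the range of $\omega_I$, and let $\omega(\rho)$ be the family of labels of the subfaces of $\rho$. Keep each $d$-face $\tau$ independently with probability $\Pr[\omega=\omega(\tau)]$. Let $X$ be generated by the kept faces, and let $n\to\infty$.

Let $\rho$ have color set $J\subsetneq[d]$. Given $\omega(\rho)$, the proportion of the $n^{d+1-|J|}$ top faces containing $\rho$ that are kept has expectation
\begin{equation}\label{eq-count}
c_J\cdot\Pr[\omega^J=\omega(\rho)],
\end{equation}
where $0<c_J\le1$ does not depend on $n$ or $\rho$. If \eqref{eq-count} is zero, then $\rho\notin X$. For each $s\ge1$, the proportion depends on $O(n^s)$ independent choices made at faces having $s$ vertices outside $\rho$, and each of these changes it by $O(n^{-s})$. By the bounded differences inequality, it is within $n^{-1/4}$ of \eqref{eq-count} except with probability $e^{-\Omega(\sqrt n)}$. So with high probability this holds for all $\rho$. The same argument applies to the number of kept faces with given labels, and to the number of vertices $u$ with given $\omega(\rho\cup u)$. In particular $|X(d)|=\Omega(n^{d+1})$, and the two listed properties follow.

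Now fix $\rho$ with \eqref{eq-count} nonzero, and distinct colors $i,j\notin J$. For vertices $u,v$ of these colors, let $W(u,v)$ be the proportion of kept faces among the top faces containing $\rho\cup\{u,v\}$. If $|J|=d-1$, put $W'=W$. Otherwise let $W'(u,v)$ be the quantity \eqref{eq-count} for $\rho\cup\{u,v\}$, so that $W-W'$ has entries $o(1)$. Given all the $\omega(\rho\cup u)$ and $\omega(\rho\cup v)$, the entries of $W'$ are independent, lie in $[0,1]$, and have means
\[
\overline W(u,v)=\mathrm{const}\cdot\Pr\bigl[\omega^{J\cup i}=\omega(\rho\cup u),\ \omega^{J\cup j}=\omega(\rho\cup v)\bigr].
\]
An $n\times n$ matrix with independent centered entries in $[-1,1]$ has operator norm $O(\sqrt n)$ except with probability $2e^{-n}$ \cite[Theorem 4.4.5]{Ver}. So with high probability $W-\overline W$ has operator norm $o(n)$, for all $\rho,i,j$. Corresponding row or column sums of $W$ and $\overline W$ either both vanish, or are $\Omega(n)$ and differ by $o(n)$. The matrix $\overline W$ arises from the conditional joint probability matrix of $\omega^{J\cup i}$ and $\omega^{J\cup j}$ by scaling, and by repeating the rows, and the columns, asymptotically equally often. Hence the normalized bipartite graph between the colors $i,j$ of $X_\rho$ has second singular value at most $\lambda+o(1)\le\lambda'$.

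It follows that $A_\rho$ has norm at most $\lambda'$ on the functions with mean zero on every color. On the functions that are constant on every color, its nontrivial eigenvalue is negative. So $X$ is a $\lambda'$-local spectral expander.
\end{proof}

\subsection{Planting an almost cocycle}

For odd $K\ge3$, let $I_K=\{-\frac{K-1}2,\dots,\frac{K-1}2\}$, and let $\oplus$ denote addition modulo $K$ with values in $I_K$.

\begin{lem}\label{lem-block}
There are random variables $u_1,\dots,u_6\in I_K$ and $b\in\{0,1\}$ such that:
\begin{enumerate}
\item The $u_j$ are uniform and pairwise independent. Each $u_j$ is independent of $b$, and $\Pr[b=1]=8/9$.
\item The integer $r=u_1+\dots+u_6$ lies in $\{0,\pm K,\pm2K\}$, and $r=0$ whenever $b=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(u_1,u_2,u_3)$ and $(u_4,u_5,u_6)$ be independent and uniform among the triples whose sum is divisible by $K$. Write their sums as $sK$ and $s'K$. Then $s\in\{0,\pm1\}$, with probabilities $p_{\pm1}=\frac{K^2-1}{8K^2}\ge\frac19$ and $p_0\ge\frac34$. Given the $u_j$, let $b=0$ with probability $1/(9p_s)$ if $s'=-s$, and with probability $0$ otherwise. Conditioned on either one of the triples, $b=0$ has probability $1/9$.
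\end{proof}

Property 1 is preserved when $u_1$ is replaced by $u_1\oplus y$ for a constant $y$.

\begin{pro}\label{pro-plant}
Let $0<\epsilon,\nu\le1/2$. There is a model of correlation at most $8\alpha^{1/4}$, with integer valued variables $a_0,\dots,a_d$, where $a_j$ is a function of $\omega^{[d]\setminus j}$, such that the following hold for $\ell=\omega_{\{0\}}$.
\begin{enumerate}
\item $\Pr[\ell\ne0]=\epsilon$, and all the $a_j$ vanish when $\ell=0$.
\item $\Pr[a_0+\dots+a_d\ne0]\le2\nu$.
\item $a_1$ is the label $\omega_{[d]\setminus1}$. Let $j\ne1$, and condition on all the other labels in $\omega^{[d]\setminus1}$ and $\omega^{[d]\setminus j}$. If $\ell\ne0$, then $a_1$ is uniform on $I_{K(\ell)}$, where $K(\ell)\ge1/\nu$ depends only on $\ell$.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{The model.} Choose an integer $H\ge1/\nu$ and an odd integer $K\ge2m/\nu$. Put $K_{n,i}=K^{(n-1)m+i}$ for $1\le n\le H$ and $1\le i\le m$, and put $K_{0,m}=0$. Form the blocks of colors $B_i=\{6i-5,\dots,6i\}$. Take three independent variables:
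\begin{itemize}
\item a level $\ell\in\{0,\dots,H\}$, with $\Pr[\ell=n]=\epsilon/H$ for $n\ge1$;
\item a coin $\chi\in\{0,1\}$, with $\Pr[\chi=1]=\sqrt\alpha$;
\item a uniform $t\in\{0,\pm1,\pm2\}$.
\end{itemize}
If $\ell=0$, all the variables defined below are zero. If $\ell=n\ge1$, apply Lemma \ref{lem-block} independently for each $i$, with modulus $K_{n,i}$, to get $(u_j)_{j\in B_i}$, $b_i$ and $r_i$. Put
\[
r_0=-\chi tK_{n-1,m},\qquad e_i=b_1\cdots b_{i-1}\quad(e_1=1),\qquad\zeta=-r_0+1_{n<H}\cdot e_mr_m .
\]
For $j\in B_i$, put $\xi_j=u_j\oplus(-r_{i-1})$ if $j$ is the first color of $B_i$, and $\xi_j=u_j$ otherwise. The labels are
\[
\omega_{\{0\}}=\ell,\qquad\omega_{\{0\}\cup B_i}=b_i,\qquad\omega_{[d]\setminus j}=\xi_j\quad(1\le j\le6m),\qquad\omega_{[d]\setminus0}=\zeta,
\]
and all other labels are constant. Put $a_0=-\zeta$, $a_j=e_i\xi_j$ for $j\in B_i$, and $a_j=0$ for $j>6m$. Each $a_j$ is a function of $\omega^{[d]\setminus j}$, and property 1 holds.

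\emph{Property 2.} Let $\ell=n\ge1$. Each of the $m$ modular additions differs from the integer addition with probability at most $2/K$. If none differs, then, as $e_{i+1}r_i=e_ir_i$,
\[
a_1+\dots+a_d=\sum_{i=1}^me_i(r_i-r_{i-1})=-r_0+e_mr_m .
\]
This equals $\zeta$ unless $n=H$. So the probability in property 2 is at most $2m/K+1/H\le2\nu$.

\emph{Property 3.} Condition on $\ell\ge1$, $\chi$ and $t$, and expose the blocks in order. Given the earlier blocks, $r_{i-1}$ is a constant, so $(\xi_j)_{j\in B_i}$ and $b_i$ satisfy property 1 of Lemma \ref{lem-block}. This proves:
\begin{itemize}
\item[$(*)$] Select from each block either two of the $\xi_j$, or $b_i$ and at most one $\xi_j$. Given $(\ell,\chi,t)$ with $\ell\ge1$, the selected variables are mutually independent, each $\xi_j$ is uniform, and each $b_i$ has mean $8/9$.
\end{itemize}
If two colors $j,j'$ lie in the same block $B_i$, then $b_i$ occurs in neither $\omega^{[d]\setminus j}$ nor $\omega^{[d]\setminus j'}$. So for all distinct $j,j'\ge1$, statement $(*)$ covers all the nonconstant labels, other than $\ell$, that occur in these two families. This gives property 3 for $j\ge2$, with $K(\ell)=K_{\ell,1}$. For $j=0$, note that $\xi_1$ is uniform given $(\ell,\chi,t,b_1,\dots,b_m,r_m)$, as $m\ge2$, and that these variables determine $\zeta$.

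\emph{The correlation.} Let $J,i,j$ be as in the definition. If $0\in J$, then $\omega^{J\cup i}$ and $\omega^{J\cup j}$ are independent given $\omega^J$, by $(*)$. Suppose that $0\notin J$, and, by symmetry, that $j\ne0$. Then $\omega^{J\cup j}$ is constant unless $J\cup j=[d]\setminus0$. In this remaining case $i=0$ and $\omega^J$ is constant, and we must bound the maximal correlation of $V=\omega^{[d]\setminus j}$ and $\zeta$.

Let $f=f(V)$ and $g=g(\zeta)$ have mean zero and variance at most one, and put $\tilde g=g-g(0)$. Then $\E fg=\E f\tilde g$. Since $\Pr[\zeta=0]\ge1/2$, we have $g(0)^2\le2$ and $\E\tilde g^2\le3$. By $(*)$, $V$ is independent of $\chi$, so
\[
\E[\chi f\tilde g]\le(\E[\chi f^2])^{1/2}(\E\tilde g^2)^{1/2}\le\sqrt3\,\alpha^{1/4}.
\]
When $\chi=0$, a nonzero value of $\zeta$ has the form $z=sK_{n,m}$, with $s\in\{\pm1,\pm2\}$ and $n=\ell<H$. The value $z$ determines $n$, and it requires $b_1=\dots=b_m=1$. So $\Pr[\chi=0,\ \zeta=z]\le\alpha\epsilon/H$. The same value is also taken whenever $\ell=n+1$, $\chi=1$, $t=s$ and some $b_i$ is zero. So $\Pr[\zeta=z]\ge\sqrt\alpha\,\epsilon/(10H)$. As $\tilde g(0)=0$, we get
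\[
\E[(1-\chi)f\tilde g]\le(\E[(1-\chi)\tilde g^2])^{1/2}\le(10\sqrt\alpha\,\E\tilde g^2)^{1/2}\le\sqrt{30}\,\alpha^{1/4}.
\]
Since $\sqrt3+\sqrt{30}<8$, the proof is complete.
\end{proof}

\subsection{Filling in the top faces}

For a map $f$ from the boundary of an oriented $d$-face $\tau$ to $\R^d$, and $x\notin f(\partial\tau)$, let $\wind(f,\tau,x)$ be the winding number of $f|_{\partial\tau}$ around $x$. Define the compact set
\[
E_\tau=f(\partial\tau)\cup\{x:\wind(f,\tau,x)\ne0\}.
\]
The next lemma combines a classical use of the Hurewicz theorem with general position.

\begin{lem}\label{lem-fill}
Let $f$ be a continuous map from the $(d-1)$-skeleton of a $d$-complex $X$ into a finite union of hyperplanes of $\R^d$. Then $f$ has a continuous extension to $X$ with the following property. For each $x\in\R^d$ there is $p\in\R^d$ such that all but at most $d$ of the faces $\tau\in X(d)$ with $x\in f(\tau)$ satisfy $p\in E_\tau$.
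\end{lem}

\begin{proof}
Let $B$ be a closed cube containing the image of $f$. Let $\Pi$ be a finite union of hyperplanes containing this image and $\partial B$. The components of $B\setminus\Pi$ are open convex polytopes. Given $\tau$, choose one point in each component on which $\wind(f,\tau,\cdot)=0$, and call the resulting set $P$. The sphere $f|_{\partial\tau}$ is null-homologous in $B\setminus P$. This space is $(d-2)$-connected and $d\ge3$, so by the Hurewicz theorem $f|_{\partial\tau}$ extends to a map $\tau\to B\setminus P$. Project each punctured component radially to its boundary. We obtain an extension $F_\tau$ with image in $E_\tau\cup\Pi$.

By compactness there is $r>0$ such that any of the sets $E_\tau$ that come within distance $r$ of a single point have a point in common. Choose generic vectors $w_\tau$ of length less than $r$. Then no point lies in $d+1$ of the sets $\Pi+w_\tau$. On a collar of $\partial\tau$ in $\tau$, let $f$ be the straight line homotopy from $f|_{\partial\tau}$ to $f|_{\partial\tau}+w_\tau$. On the rest of $\tau$, let it be a copy of $F_\tau+w_\tau$. Every point of $f(\tau)$ now lies in $\Pi+w_\tau$ or within distance $r$ of $E_\tau$, and the claim follows.
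\end{proof}

\subsection{Proof of Theorem \ref{thm-counter}}

We may assume that $c\le1$. Put $\epsilon=c/(2d+7)$.

\medskip\noindent\emph{Positions.} For $d+1$ points in $\R^d$, call the union of the convex hulls of any $d$ of them their \emph{frame}. The frame of independent uniform points of $[0,1]^d$ almost surely misses any given point. By compactness, there is $h>0$ such that each $x\in\R^d$ is within distance $2h\sqrt d$ of this frame with probability at most $\epsilon$. Round the points down to $h\Z^d$, and call the results $x_0,\dots,x_d$. Each $x$ is within distance $h\sqrt d$ of their frame with probability at most $\epsilon$. Let $w(x)\in\{0,\pm1\}$ be the winding number around $x$ of the boundary of the affine simplex $[x_0,\dots,x_d]$, with $w(x)=0$ on the frame.

\medskip\noindent\emph{Cubes.} Choose integers $R\ge d/\epsilon$ and $D$ with $(1-\epsilon)^D\le\epsilon$. For $1\le k\le R$, let $G_k$ be the tiling by cubes of side $h$ with vertex set $h\Z^d+\frac{kh}R(1,\dots,1)$. A given point is at distance less than $\frac h{2R}$ from the walls of $G_k$ for at most $d$ values of $k$, one for each coordinate. For each $k$ and each cube $Q$ of $G_k$ that meets $[0,1]^d$, make a list of $D$ \emph{copies} of $Q$. These are translates of $Q$ by generic vectors of length less than $\frac h{2R}$. Let $\mathcal C$ be the finite set of all the copies. No two of them have facets in a common hyperplane, so each point lies on the boundary of at most $d$ members of $\mathcal C$. Put $\nu=\epsilon/(3|\mathcal C|)$.

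\medskip\noindent\emph{The model.} Take the independent product of one model from Proposition \ref{pro-plant} for each $C\in\mathcal C$, with variables $\ell^C$ and $a_j^C$. Add to the label $\omega_{\{j\}}$ the independent position $x_j$, and add to $\omega_{\{0\}}$ an independent uniform index $k\in\{1,\dots,R\}$. The correlation is still at most $8\alpha^{1/4}$.

Call $C$ \emph{active} if $\ell^C\ne0$. Call it \emph{chosen} if it is the first active copy in the list of some cube of $G_k$. Put $y_C=-w(\text{center of }C)$ if $C$ is chosen, and $y_C=0$ otherwise. Now modify the model by replacing the label $a_1^C$ with $a_1^C\oplus y_C$ for every active $C$, leaving all other labels as they were.

This does not change the law of any pair $(\omega^{J\cup i},\omega^{J\cup j})$. Indeed, the labels $a_1^C$ occur only in pairs of the form $(\omega^{[d]\setminus1},\omega^{[d]\setminus j})$. The $y_C$ are functions of the vertex labels, all of which occur in such a pair. Given the other labels in the pair, the $a_1^C$ with $C$ active are independent and uniform, by property 3. So the modified model also has correlation at most $8\alpha^{1/4}$.

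Each new modular addition differs from the integer addition with probability at most $\nu$. By property 2, except with probability $3\nu|\mathcal C|=\epsilon$, the modified model satisfies
\begin{equation}\label{eq-absorb}
a_0^C+\dots+a_d^C=y_C\qquad\text{for all }C\in\mathcal C .
\end{equation}

\medskip\noindent\emph{The complex and the map.} Let $X$ be given by Lemma \ref{lem-real} for the modified model, with $\lambda'=10\cdot2^{-d/150}$ and the above $\nu$. Orient all faces by increasing color. For a $(d-1)$-face $\sigma$ missing the color $j$, put $z_C(\sigma)=(-1)^ja_j^C$, evaluated on the labels of the subfaces of $\sigma$. Then $\delta z_C(\tau)=a_0^C+\dots+a_d^C$.

Let $f_0$ be the affine map that sends each vertex to its position. Change it in the interior of each $(d-1)$-face $\sigma$ as follows. For each $C$ with $z_C(\sigma)\ne0$, pinch off a sphere, map it to $\partial C$ with degree $z_C(\sigma)$, and join it to $f_0(\sigma)$ along a polygonal arc. As $d\ge3$, all these arcs can be chosen with pairwise disjoint interiors. Let $f$ be the resulting map on the $(d-1)$-skeleton. Its image lies in finitely many hyperplanes. By property 1, $f(\partial\tau)$ consists of the frame of $\tau$, boundaries of cubes that are active for $\tau$, and interiors of arcs. For $x\notin f(\partial\tau)$,
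\begin{equation}\label{eq-wind}
\wind(f,\tau,x)=w(x)+\sum_{C\ni x}\delta z_C(\tau).
\end{equation}

\medskip\noindent\emph{The overlap.} Fix $x\in\R^d$. In the model, each of the following events has probability at most $\epsilon$, except for the last, which has probability at most $d\epsilon$.
\begin{enumerate}
\item[(a)] $x$ is within distance $h\sqrt d$ of the frame.
\item[(b)] $x$ is at distance less than $\frac h{2R}$ from the walls of $G_k$.
\item[(c)] $x$ is interior to a cube of $G_k$ that meets $[0,1]^d$ and has no active copy.
\item[(d)] Equation \eqref{eq-absorb} fails.
\item[(e)] $x$ lies on the boundary of an active cube.
\end{enumerate}
Also, $x$ is interior to at most one arc, and the $(d-1)$-face of this arc lies in at most a $\nu$-fraction of the $d$-faces. So for all but a $(d+6)\epsilon$-fraction of the $d$-faces $\tau$ of $X$, none of (a)--(e) occurs and $x\notin f(\partial\tau)$.

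Take such a $\tau$, and let $Q$ be the cube of $G_k$ containing $x$. As (b) fails, $x$ lies in every copy of $Q$, and in no copy of another cube of $G_k$. If $Q$ meets $[0,1]^d$, then $x$ lies in exactly one chosen cube $C$, as (c) fails. This cube misses the frame, as (a) fails, so $y_C=-w(x)$. If $Q$ does not meet $[0,1]^d$, then $w(x)=0$ and $x$ lies in no chosen cube. In both cases \eqref{eq-absorb} and \eqref{eq-wind} give $\wind(f,\tau,x)=0$, so $x\notin E_\tau$.

Thus every point lies in $E_\tau$ for at most a $(d+6)\epsilon$-fraction of the $d$-faces. Extend $f$ to $X$ by Lemma \ref{lem-fill}. Since $1/|X(d)|\le\nu\le\epsilon$, every point of $\R^d$ is covered by a fraction of at most $(2d+6)\epsilon<c$ of the $d$-faces. \qed

\section{Ramanujan complexes}\label{sec-ram}

To apply Theorem \ref{thm-main} it is enough to know the links of dimension one, by the following theorem of Oppenheim.

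\begin{thm}[\cite{Opp1}]\label{thm-trickle}
Let $X$ be a $d$-complex all of whose links of positive dimension, including $X$ itself, are connected. If the links of dimension one have second eigenvalue at most $\lambda$, where $0<\lambda<1/d$, then $X$ is a $\frac{\lambda}{1-(d-1)\lambda}$-local spectral expander.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor-ram}]
The complex $X$ is connected. Its other links of positive dimension are spherical buildings, so they are connected too. Those of dimension one are generalized $m$-gons, with $m\in\{2,3,4,6\}$ and with degrees $s+1,t+1\ge q+1$. By \cite{FH}, the squares of their normalized second eigenvalues are, respectively,
\[
0,\qquad\frac{s}{(s+1)^2},\qquad\frac{s+t}{(s+1)(t+1)},\qquad\frac{s+t+\sqrt{st}}{(s+1)(t+1)} .
\]
All of these are at most $3/q\le(\theta/2)^2$. By Theorem \ref{thm-trickle}, $X$ is a $\theta$-local spectral expander, and Theorem \ref{thm-main} applies.
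\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-const}]
Fix a prime power $q\ge12(2d+2)^{12d+18}$. Lubotzky, Samuels and Vishne \cite{LSV} construct an explicit infinite family of finite complexes $\Gamma\backslash\mathcal B$ covered by the building $\mathcal B$ of $PGL_{d+1}(\F_q((t)))$. Replace each $\Gamma$ by its type-preserving subgroup, which has index at most $d+1$. The new quotients are partite, and their degrees are those of $\mathcal B$. Now apply Corollary \ref{cor-ram}.
\end{proof}

We end with the questions that our results leave open.

\begin{rem}
Evra and Kaufman \cite{EK}, following Lubotzky, conjecture that Ramanujan complexes are themselves cosystolic expanders over $\F_2$. For large thickness, Corollary \ref{cor-ram} proves the analogue in characteristic zero, as well as the overlapping property that the conjecture would imply. It does not prove the statement over $\F_2$, because Lemma \ref{lem-acyclic} gives no control of torsion in the cohomology of dense subcomplexes.
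\end{rem}

\begin{rem}
We do not know whether the factor $\log d$ in \eqref{eq-threshold} is needed, or whether the bound $2^{-O(d^2)}$ for general complexes can be brought to the form of the partite one. The complexes of Theorem \ref{thm-counter} have unbounded degree. It remains possible that $\lambda<1/d$ implies overlap with a constant that also depends on the degree.
\end{rem}

\begin{thebibliography}{FGLNP}
\small
\bibitem[BS]{BS} U. Bader and R. Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, arXiv:2407.19783.
\bibitem[CL]{CL} M. Chapman and A. Lubotzky, \emph{Stability of homomorphisms, coverings and cocycles II: examples, applications and open problems}, Adv. Math. (2025).
\bibitem[DD]{DD} Y. Dikstein and I. Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, APPROX/RANDOM 2024; arXiv:2304.01608.
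\bibitem[DKW]{DKW} D. Dotterrer, T. Kaufman and U. Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata 195 (2018).
\bibitem[EK]{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024), 39--68; arXiv:1510.00839.
\bibitem[FH]{FH} W. Feit and G. Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra 1 (1964).
\bibitem[FGLNP]{FGLNP} J. Fox, M. Gromov, V. Lafforgue, A. Naor and J. Pach, \emph{Overlap properties of geometric expanders}, J. Reine Angew. Math. 671 (2012).
\bibitem[Gar]{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[Gro]{Gro} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).
\bibitem[GW]{GW} A. Gundert and U. Wagner, \emph{On eigenvalues of random complexes}, Israel J. Math. 216 (2016).
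\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).
\bibitem[KM]{KM} T. Kaufman and D. Mass, \emph{Double balanced sets in high dimensional expanders}, APPROX/RANDOM 2022.
\bibitem[LM]{LM} N. Linial and R. Meshulam, \emph{Homological connectivity of random 2-complexes}, Combinatorica 26 (2006).
\bibitem[Lub]{Lub} A. Lubotzky, \emph{High dimensional expanders}, Proc. ICM 2018, Vol. 1, 705--730.
\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels and U. Vishne, \emph{Explicit constructions of Ramanujan complexes of type $\tilde A_d$}, European J. Combin. 26 (2005).
\bibitem[OAI]{OAI} OpenAI, \emph{Bounded-degree coboundary expanders in every dimension}, preprint, September 2026, github.com/openai/math.
\bibitem[Opp1]{Opp1} I. Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders part I: descent of spectral gaps}, Discrete Comput. Geom. 59 (2018).
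\bibitem[Opp2]{Opp2} I. Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders part II: mixing and geometrical overlapping}, Discrete Comput. Geom. 64 (2020).
\bibitem[ST]{ST} P. D. Seymour and R. Thomas, \emph{Graph searching and a min-max theorem for tree-width}, J. Combin. Theory Ser. B 58 (1993).
\bibitem[Ver]{Ver} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.
\bibitem[Wit]{Wit} H. S. Witsenhausen, \emph{On sequences of pairs of dependent random variables}, SIAM J. Appl. Math. 28 (1975).
\end{thebibliography}

\end{document}
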